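\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qtn}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}

\title{Left-orderable arithmetic lattices in $\SO(n,1)$ and $\SU(n,1)$}
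\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every arithmetic lattice in $\SO(n,1)$, apart from the triality
lattices in $\SO(7,1)$, has a subgroup of finite index that is locally
indicable, and therefore left-orderable. The case that required proof is that of
lattices defined by quaternion algebras. We obtain the same conclusion for
cocompact arithmetic lattices of simplest type in $\SU(n,1)$, in every
dimension, under a ramification hypothesis that holds automatically unless the
discriminant of the field of definition is a power of $2$. The proof applies
Smith theory to line bundles on abelian varieties with complex multiplication.
\end{abstract}

\section{Introduction}

The goal of this paper is to show that most of the classical arithmetic lattices
acting on real and complex hyperbolic space virtually admit left-invariant
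orders. In the real case we treat all arithmetic lattices outside one
exceptional family in dimension seven. In the complex case we treat cocompact
lattices defined by hermitian forms over CM fields, with a restriction that only
concerns fields ramified at the prime $2$ alone.

\medskip

A group is \emph{left-orderable} if it carries a total order invariant under
left multiplication. For countable groups this is the same as acting faithfully
on $\R$ by orientation-preserving homeomorphisms. A group is \emph{locally
indicable} if each of its nontrivial finitely generated subgroups maps onto
$\Z$, and such groups are left-orderable by a theorem of Burns and Hale
\cite{BH}. Deroin and Hurtado \cite{DH} proved that an irreducible lattice in a
connected semisimple Lie group with finite center and real rank at least two is
never left-orderable. As they point out in \cite[\S 1.1]{DH}, the situation in
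rank one is poorly understood.

\begin{qtn}\label{qtn:main}
Which lattices in $\SO(n,1)$ and $\SU(n,1)$ are virtually left-orderable? Which
are virtually locally indicable?
\end{qtn}

For $\SO(n,1)$ with $n\ge3$, the known positive answers come from virtual
embeddings in right-angled Artin groups. These exist for all lattices when $n=3$
by work of Agol and Wise \cite{Agol,Wise}, and for arithmetic lattices defined
by quadratic forms (\emph{type I}) by work of Bergeron, Haglund, and Wise
\cite{BHW}. In each odd dimension there is a second family of arithmetic
lattices (\emph{type II}), defined by skew-hermitian forms over quaternion
division algebras. For $n\ge5$ these lack the totally geodesic hypersurfaces on
which \cite{BHW} depends. When $n\ne3,7$, every arithmetic lattice is of type I
or II, and for $n=7$ the remaining ones are the triality lattices; see
\cite[\S 3]{BBKS}. Our first result is the following.

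\begin{thm}\label{thm:real}
Every arithmetic lattice of type I or II in $\SO(n,1)$, $n\ge2$, is virtually
locally indicable. Consequently, every arithmetic lattice in $\SO(n,1)$ that is
not a triality lattice in $\SO(7,1)$ is virtually left-orderable.
\end{thm}

In complex hyperbolic geometry, Agol and Stover \cite{AS} found a congruence
subgroup of one Deligne--Mostow lattice in $\PU(2,1)$ that is RFRS, hence
locally indicable. This is the only example recorded in \cite{DH}, and we know
of no published example with $n\ge3$. Recall that an arithmetic lattice in
$\SU(n,1)$ is of \emph{simplest type} if it is defined by a hermitian form over
a CM field $E$. Write $F$ for the maximal totally real subfield of $E$. For
$n\ge2$ the lattice is cocompact exactly when $F\ne\Q$, that is, exactly when
some finite place of $F$ is ramified over $\Q$.

\begin{thm}\label{thm:complex}
Let $\Gamma<\SU(n,1)$, $n\ge2$, be an arithmetic lattice of simplest type
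associated with $E/F$. Suppose that some finite place of $F$ is ramified over
$\Q$ and at most tamely ramified in $E$. Then $\Gamma$ is virtually locally
indicable, hence virtually left-orderable. In particular, this holds for every
$E$ and every $n$ if the discriminant of $F$ has an odd prime factor.
\end{thm}

The lattices in both theorems are known to have positive virtual first Betti
number. See Kazhdan \cite{Kazhdan} for $\SU(n,1)$, and Raghunathan and
Venkataramana \cite{RV}, whose embedding of type II lattices in unitary groups
we use. Local indicability asks for much more, since a single subgroup
$\Gamma_0$ of finite index must work for all of its subgroups $H$ at once. As in
\cite{AS}, the starting point is that a nontrivial subgroup of a deep $p$-adic
congruence subgroup has a nontrivial congruence character to $\Z/p$. Agol and
Stover lift such characters to $\Z$ by verifying that a particular first
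homology group has no $p$-torsion. We do not lift the character. Instead we show
that its existence is incompatible with the vanishing of $\Hom(H,\Q)$.

Here is an outline. The lattice acts on a CM abelian variety, preserving an
indefinite line bundle and commuting with an automorphism $\rho$ of order $p$.
Taking cohomology relative to an arrangement of abelian subvarieties and
restricting to the origin gives a degree two class $\theta$ in the cohomology of
$H\times\langle\rho\rangle$. We deform the line bundle over a product $C\times
C$ of finite group schemes, in such a way that the congruence character is
invisible on the two axes. On each axis, the restriction of $\theta$ to $H$ is a
cup product of degree one classes with unipotent coefficients, so it vanishes if
$\Hom(H,\Q)=0$. The congruence character then forces the restriction of $\theta$
to $\langle\rho\rangle$ to vanish in characteristic $p$, and this contradicts
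Smith theory.

Several of these tools have precedents. Kings and Sprang \cite{KS} obtain
cocycles for arithmetic groups from equivariant coherent cohomology of CM
abelian schemes, using the Poincar\'e bundle. Cohomology relative to an
arrangement is a familiar source of unipotent objects \cite{BGSV}. Our
Lemma~\ref{lem:smith} is a coherent form of the localization theorem in
equivariant cohomology \cite{Quillen1}.

We do not answer Question~\ref{qtn:main} for triality lattices, for lattices in
$\SU(n,1)$ defined by division algebras, or for nonarithmetic lattices. Within
the simplest type, the following is left open.

\begin{qtn}
Does the conclusion of Theorem~\ref{thm:complex} hold when $F=\Q$, or when every
place of $F$ ramified over $\Q$ is dyadic and ramifies in $E$?
\end{qtn}

\medskip

In \S\ref{sec:ind} we prove two lemmas on groups with no homomorphisms to $\Q$.
The line bundles and group schemes that we need are studied in
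\S\ref{sec:bundles}. In \S\ref{sec:crit} we construct $\theta$ and deduce a
criterion for a subgroup to be indicable. This criterion is verified in
\S\ref{sec:proofs}, which proves both theorems.

\section{Local indicability}\label{sec:ind}

This section contains the group theory used in the paper. To show that
$\Gamma_0$ is locally indicable, it is enough to show that $\Hom(H,\Q)\ne0$ for
every nontrivial $H\le\Gamma_0$. We therefore record some consequences of the
vanishing of $\Hom(H,\Q)$.

\begin{lem}\label{lem:unip}
Suppose that $\Hom(H,\Q)=0$. Let $S$ be a commutative ring with torsion-free
additive group, and let $H$ act on $M=S^d$ by unipotent upper triangular
matrices. Then the action is trivial and $H^1(H,M)=0$.
\end{lem}

\begin{proof}
Every homomorphism from $H$ to a torsion-free abelian group is trivial. Applying
this to the successive superdiagonals shows that the action is trivial. Then
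$H^1(H,M)=\Hom(H,M)=0$.
\end{proof}

Let $\cO$ be a complete discrete valuation ring of characteristic zero with
residue field $k$, and let $C$ be a connected finite flat group scheme over
$\cO$. The coordinate ring $R$ of $C\times C$ is local, with maximal ideal
$\fm$. Let $I_1$ and $I_2$ be the ideals of $C\times0$ and $0\times C$, and set
\[
R_i=R/I_i,\qquad J=I_1I_2 .
\]
The coordinate ring of $C$ is the direct sum of $\cO$ and the augmentation
ideal. It follows that $J=I_1\cap I_2$ and that
\begin{equation}\label{eq:axes}
0\longrightarrow R/J\longrightarrow R_1\oplus R_2\longrightarrow\cO
\longrightarrow0
\end{equation}
is exact.

\begin{lem}\label{lem:axes}
Let $H$ and $\Sigma$ be groups with $\Hom(H,\Q)=0$. Let $P$ be a free $R$-module
of finite rank with an $R$-linear action of $H\times\Sigma$, and let $\theta\in
H^2(H\times\Sigma,P)$. Assume the following.
\begin{enumerate}
\item For $i=1,2$, the group $H$ acts trivially on $P/I_iP$, and $\theta$ maps
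to zero in $H^2(H,P/I_iP)$.
\item Some $\gamma\in H$ acts on $P$ by a triangular matrix all of whose
diagonal entries equal an element $\chi\in R$ with $\chi-1\notin\fm J$.
\end{enumerate}
Then $\theta$ maps to zero in $H^2(\Sigma,P/\fm P)$.
\end{lem}

\begin{proof}
By \eqref{eq:axes}, $P/JP$ is an $\cO$-module direct summand of $P/I_1P\oplus
P/I_2P$, on which $H$ acts trivially. Hence $H$ acts trivially on $P/JP$ and
$\theta$ maps to zero in $H^2(H,P/JP)$. Also $H^1(H,P/JP)=0$. The
Hochschild--Serre spectral sequence now shows that the image of $\theta$ in
$H^2(H\times\Sigma,P/JP)$ is inflated from $\Sigma$.

Pull $\theta$ back to $\Z\times\Sigma$, where $1\in\Z$ maps to $\gamma$. The
cohomology of $\Z\times\Sigma$ is computed by the total complex of $\gamma-1$
acting on the cochains $C^*(\Sigma,P)$. Thus the pullback is represented by a
cocycle $\kappa\in C^2(\Sigma,P)$, which represents $\theta|_\Sigma$, together
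with $\psi\in C^1(\Sigma,P)$ such that
\begin{equation}\label{eq:psi}
d\psi=(\gamma-1)\kappa .
\end{equation}
Since the class is inflated modulo $J$, the cochain $\psi$ is a coboundary
modulo $J$. Subtracting a coboundary, we may assume that $\psi$ has values in
$JP$.

Choose a $k$-linear map $\lambda:J/\fm J\to k$ with $\lambda(\chi-1)\ne0$. It
induces a $\Sigma$-equivariant map $\lambda:JP=J\otimes_RP\to P/\fm P$. The
$R$-linear map $\lambda\circ(\gamma-1):P\to P/\fm P$ descends to an endomorphism
$u$ of $P/\fm P$ that commutes with $\Sigma$. It is triangular with diagonal
entries $\lambda(\chi-1)$, so it is invertible. Applying $u^{-1}\lambda$ to
\eqref{eq:psi} shows that $\kappa$ is a coboundary modulo $\fm$.
\end{proof}

\section{Line bundles on CM abelian varieties}\label{sec:bundles}

In this section we describe how an arithmetic group acts on the cohomology of
certain line bundles, and we construct the group scheme $C$. Throughout,
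$\ee(t)=\exp(2\pi it)$. We also regard $\ee$ as a character of
$\Q_p/\Z_p\subset\Q/\Z$.

\subsection{The action on cohomology}\label{ssec:action}

Let $V$ be an $E$-vector space of dimension $n+1\ge3$ with a skew-hermitian form
$h$, linear in the first variable. We assume that, up to scalars, $h$ has
signature $(n,1)$ at one real place of $F$ and is definite at the others. Let
$\Gamma$ be an arithmetic subgroup of $\SU(V,h)(F)$.

A CM type $\Phi$ of $E$ makes $V\otimes_\Q\R$ a complex vector space, on which
$\omega=\Tr_{E/\Q}h$ is the imaginary part of a hermitian form $\mathsf H$.
After multiplying $h$ by an element of $F^\times$ with suitable signs, $\mathsf
H$ has exactly one negative eigenvalue. We then say that $h$ is \emph{adapted}
to $\Phi$, and we assume this from now on.

Let $Y$ be a totally positive definite hermitian space over $E$ of dimension
$r$. Give $V_Y=V\otimes_EY$ the tensor product form, and keep the notation $h$,
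$\omega$, $\mathsf H$. Now $\mathsf H$ has $r$ negative eigenvalues. For a
lattice $\Lambda\subset V_Y$ with $\omega(\Lambda,\Lambda)\subset2\Z$, write
$\Lambda^\vee$ for its dual under $\omega$. The torus
$A_\Lambda=(V_Y\otimes_\Q\R)/\Lambda$ is isogenous to a power of the CM abelian
variety $A_\Phi=\C^\Phi/\cO_E$. Let $L$ be the line bundle on $A_\Lambda$ with
hermitian form $\mathsf H$ and trivial semicharacter. By the vanishing and index
theorems \cite[\S 16]{Mumford}, its cohomology is concentrated in degree $r$ and
has dimension $[\Lambda^\vee:\Lambda]^{1/2}$.

The map $z\mapsto L_z=t_z^*L\otimes L^{-1}$ identifies the dual abelian variety
with $(V_Y\otimes_\Q\R)/\Lambda^\vee$. If an automorphism of an abelian scheme
preserves the class of a line bundle rigidified along the zero section, it has a
unique lift that respects the rigidification. All actions on cohomology are
defined using these lifts.

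For $\gamma\in\Gamma$, define a hermitian form $q_\gamma$ and a quadratic form
$Q_\gamma$ on $V_Y$ by
\begin{equation}\label{eq:Q}
q_\gamma(x,y)=\tfrac12h\big(x,(\gamma-\gamma^{-1})y\big),\qquad
Q_\gamma(z)=\tfrac12\omega(z,\gamma z)=\Tr_{F/\Q}\,q_\gamma(z,z).
\end{equation}

\begin{lem}\label{lem:weil}
Let $\Lambda_0\subset V_Y$ be a $\Gamma$-stable lattice with
$\omega(\Lambda_0,\Lambda_0)\subset2\Z$.
\begin{enumerate}
\item Some congruence subgroup $\Gamma_0\le\Gamma$ acts trivially on
$H^r(A_{\Lambda_0},L)$.
\item Let $\gamma\in\Gamma_0$ preserve a lattice $\Lambda\subset\Lambda_0$, and
let $x\in V_Y$ and $c\in\Q$. Suppose that every class in
$(x+\Lambda^\vee)/\Lambda_0^\vee$ has a representative $z$ with
$(\gamma-1)z\in\Lambda_0$ and $Q_\gamma(z)\equiv c\pmod\Z$. Then $\gamma$ acts
on $H^r(A_\Lambda,L\otimes L_x)$ by the scalar $\ee(c)$.
\end{enumerate}
\end{lem}

\begin{proof}
Local sections of $L$ are local holomorphic functions on $V_Y\otimes_\Q\R$ fixed
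by $\tau_z$ for all $z\in\Lambda$, where
\[
(\tau_z\varphi)(u)=\exp\big(-\pi\mathsf H(u,z)-\tfrac\pi2\mathsf H(z,z)\big)\,
\varphi(u+z).
\]
Let $g\in\SU(V,h)(F)$ act by $\varphi\mapsto\varphi\circ g^{-1}$. Then
\[
\tau_x\tau_y=\ee\big(-\tfrac12\omega(x,y)\big)\tau_{x+y},\qquad
g\tau_zg^{-1}=\tau_{gz}.
\]
These operators, for $z\in V_Y$, act on $\Omega=\varinjlim_\Lambda
H^r(A_\Lambda,L)$, and $H^r(A_\Lambda,L)$ is the subspace $\Omega^\Lambda$ fixed
by $\tau(\Lambda)$. Because of its dimension, $\Omega^\Lambda$ is irreducible
under $\tau(\Lambda^\vee)$. Therefore $\Omega$ is the irreducible smooth
representation of the Heisenberg group of $V_Y$ over the finite adeles, as in
the ample case \cite{Tata}.

The metaplectic extension splits over the adelic points of a unitary group
\cite[Prop.~3.1.1]{GR}. So the finite adelic points of $\SU(V,h)$ have a smooth
linear action on $\Omega$ that also satisfies $g\tau_zg^{-1}=\tau_{gz}$. By
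Schur's lemma, the two actions of $\SU(V,h)(F)$ differ by a character. Since
$\dim V\ge3$, this group has no proper noncentral normal subgroup
\cite[Thm.~9.5]{PR}, so the character is trivial. The first part now follows
from smoothness.

For the second part, decomposing under $\Lambda_0$ gives
\[
H^r(A_\Lambda,L\otimes L_x)=\tau_x\Omega^\Lambda
=\bigoplus_{z\in(x+\Lambda^\vee)/\Lambda_0^\vee}\tau_z\Omega^{\Lambda_0}.
\]
If $v\in\Omega^{\Lambda_0}$ and $\ell=\gamma z-z\in\Lambda_0$, then
\[
\gamma\tau_zv=\tau_{z+\ell}v=\ee\big(\tfrac12\omega(z,\ell)\big)\tau_z\tau_\ell
v=\ee(Q_\gamma(z))\tau_zv.\qedhere
\]
\end{proof}

When $(\gamma-1)z\in\Lambda_0$, the class of $Q_\gamma(z)$ modulo $\Z$ depends
only on $z$ modulo $\Lambda_0$. The $p$-primary part of $V_Y/\Lambda_0$ is
$(V_Y\otimes\Q_p)/(\Lambda_0\otimes\Z_p)$, so we may apply the lemma with
$p$-adic representatives $z$.

\subsection{A finite group scheme}\label{ssec:group}

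Fix a place $\fp$ of $F$ over a rational prime $p$. A subscript $\fp$ denotes
completion. Let $\fo$ be the ring of integers of $E_\fp=E\otimes_FF_\fp$, and
let $\fd$ be its different over $\Z_p$. We will be in one of two situations:
\begin{itemize}
\item[(A)] $\fp$ ramifies in $E$, and $\varpi$ is a uniformizer of $E_\fp$;
\item[(B)] $\fp$ is ramified over $\Q$, and $\varpi$ is a uniformizer of
$F_\fp$.
\end{itemize}

Fix an embedding of $\overline\Q\subset\C$ in $\overline\Q_p$. Let $\cO$ be the
ring of integers of a finite extension of the completed maximal unramified
extension of $\Q_p$, so that $k=\overline{\mathbb F}_p$. Abelian varieties with
CM have potentially good reduction \cite{SerreTate}. We enlarge $\cO$ when
necessary so that the finitely many abelian varieties under discussion extend to
abelian schemes over $\cO$, together with their homomorphisms and the line
bundles and torsion points that we use.

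Let $G=A_\Phi[\fp^\infty]$, a $p$-divisible group with Tate module $\fo$, and
set $C=G[\varpi]$. We label the $\cO$-points of $C$ by $a\in\fo/\varpi\fo$, with
$a$ corresponding to $a/\varpi\in E_\fp/\fo$.

\begin{lem}\label{lem:group}
The CM type $\Phi$ can be chosen so that $C$ is connected and the following
holds, in the notation of \S\ref{sec:ind}. For every $t\in\varpi^{-1}\fd^{-1}$
with $t\notin\fd^{-1}$, the function
\[
\chi_t(a,b)=\ee\big(\Tr_{E_\fp/\Q_p}(ta\bar b)\big)
\]
on the points of $C\times C$ belongs to $R$, and $\chi_t-1\notin\fm J$.
\end{lem}

\begin{proof}
We first arrange that $C_k\cong\alpha_p^s$ for some $s$; see \cite{Demazure} for
the Dieudonn\'e theory. The covariant Dieudonn\'e module $\mathbb D$ of $G_k$ is
free of rank one over $\fo\otimes_{\Z_p}W(k)$. This ring is a product of
discrete valuation rings indexed by the homomorphisms $j:\fo\to k$. Let
$\varepsilon$ and $v$ be the valuations of $p$ and $\varpi$ in each factor, and
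let $a_j$ be the number of elements of $\Phi$ that induce $j$. The cokernel of
Verschiebung is the Lie algebra, so its components have lengths $a_j$. The
components of the cokernel of Frobenius therefore have lengths
$\varepsilon-a_j$, in some order. Both operators thus vanish on $\mathbb
D/\varpi\mathbb D$, and $C_k\cong\alpha_p^s$, provided that
\[
v\le a_j\le\varepsilon-v\quad\text{for all }j.
\]

Let $e$ be the ramification index of $\fp$ over $\Q$. If $\fp$ ramifies in $E$,
then complex conjugation fixes every $j$, so $\varepsilon=2e$ and $a_j=e$ for
any $\Phi$. Here $v=1$ in case (A) and $v=2\le e$ in case (B). If $\fp$ does not
ramify in $E$, we are in case (B), with $v=1$ and $\varepsilon=e\ge2$. Complex
conjugation then permutes the $j$ freely, and we choose $\Phi$ with
$(a_j,a_{\bar\jmath})=(1,e-1)$ for each conjugate pair. The inequalities hold in
every case.

Next, the Weil pairing of an $E$-compatible polarization has the form
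$\Tr(ca\bar b)$ on $\fo$. The $E_\fp$-multiples of the polarization that are
integral on Tate modules are homomorphisms $G\to G^\vee$. They form a free
$\fo$-module of rank one, generated by an isomorphism. The pairings that they
induce on $C\times C$ are exactly the $\chi_t$ with $t\in\varpi^{-1}\fd^{-1}$,
so these functions lie in $R$. If $t\notin\fd^{-1}$, the homomorphism is not
divisible by $\varpi$, so it is nonzero on $\mathbb D/\varpi\mathbb D$. Thus
$\chi_t$ reduces to a nontrivial pairing on $\alpha_p^s\times\alpha_p^s$. Such a
pairing is a product of truncated exponentials $\prod\exp(c_{il}x_iy_l)$ with
some $c_{il}\ne0$. The monomials $x_iy_l$ form a basis of $J/\fm J$, so
$\chi_t-1\notin\fm J$.
\end{proof}

\section{Indicability and the cup product}\label{sec:crit}

We now construct the class $\theta$ and use it to prove our criterion for
indicability. We keep the notation of \S\ref{sec:bundles}, with $\Phi$ as in
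Lemma~\ref{lem:group}.

\subsection{An arrangement of subspaces}\label{ssec:arr}

Let $\Delta=\{a\in\Z^p:\sum a_i=0\}$, with the standard inner product. Its dual
lattice is $\Delta^*=\Delta+\Z w$, where
\[
w=(1,0,\dots,0)-\tfrac1p(1,\dots,1),\qquad \ip ww=\tfrac{p-1}p .
\]
Let $\Sigma=\langle\rho\rangle$ be the group of cyclic permutations of the
coordinates. It fixes no nonzero vector of $\Delta$, and
$(\rho-1)\Delta^*\subset\Delta$.

A \emph{flat} is the subspace of $\Delta\otimes\Q$ consisting of the vectors
that are constant on the blocks of a given partition of $\{1,\dots,p\}$ into at
least two blocks. In particular, flats are nonzero. Throughout, a subspace
written as a subscript on a vector denotes orthogonal projection. The orthogonal
complement of a flat $T$ is spanned by a root lattice whose discriminant is the
product of the block sizes, which is prime to $p$. The projection of $\Delta^*$
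to this complement lies in the dual of that root lattice. Hence
\begin{equation}\label{eq:flat}
\ip{a_T}{b_T}\equiv\ip ab\pmod{\Z_p}\qquad\text{for all }a,b\in\Delta^*.
\end{equation}

Let $N$ be the hermitian space over $E$ with orthogonal basis $n_1,n_2$ of norms
$1$ and $p^3-1$. Set
\[
W=N\otimes_\Z\Delta,\qquad d=\dim_EW=2(p-1).
\]
Let $\cP$ be the poset of subspaces $(En_1\otimes T_1)\oplus(En_2\otimes T_2)$
of $W$, where $T_1$ and $T_2$ are flats. Since $p$ is prime, $\Sigma$ acts
freely on $\cP\smallsetminus\{W\}$.

Let $\cF$ be a contravariant functor from $\cP$ to bounded below complexes of
modules over a commutative ring $S$. Let $K(\cF)$ be the total complex of the
double complex with $r$th column
\[
\bigoplus_{W=Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_r}\cF(Y_r).
\]
The horizontal differential is the alternating sum over the omissions of one of
$Y_1,\dots,Y_r$, where omitting the last term uses the restriction map of $\cF$.

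\begin{lem}\label{lem:K}
Suppose that every $\cF(Y)$ has a single nonzero cohomology module, which is
free of finite rank.
\begin{enumerate}
\item If this module lies in degree $\dim Y-c$ for a constant $c$, then the
cohomology of $K(\cF)$ is concentrated in degree $d-c$. It has a natural
filtration whose graded pieces are direct sums of copies of the modules
$H^*(\cF(Y))$.
\item If $\cF$ is constant with cohomology $S$ in degree $0$, then the
cohomology of $K(\cF)$ is concentrated in degree $d-2$. There it equals
$B\otimes S$, for a free abelian group $B$ of finite rank with an action of
$\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
By Folkman's theorem \cite{Folkman}, the proper part of a geometric lattice of
rank $m$ has free reduced cohomology concentrated in degree $m-2$. Filter
$K(\cF)$ by the codimension of $Y_r$. The chains ending at $Y\ne W$ contribute
the tensor product of $\cF(Y)$ with the augmented cochain complex of the open
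interval $(Y,W)$, shifted up by two. The interval $[Y,W]$ is a product of
partition lattices and has rank $d-\dim Y$. This contribution, like that of
$Y=W$, therefore has cohomology only in degree $d-c$. This gives the first part.

In the second part, $K(\cF)$ computes the reduced cohomology of
$\cP\smallsetminus\{W\}$, shifted up by one. By \cite[Prop.~1.9]{Quillen2}, this
poset is homeomorphic to the join of two copies of the proper part of the
partition lattice, which has rank $p-1$. Its reduced cohomology is thus free and
concentrated in degree $2(p-3)+1=d-3$.
\end{proof}

\subsection{Smith theory}

Let $\Lambda\subset V_W$ be a $\Sigma$-stable lattice with
$\omega(\Lambda,\Lambda)\subset2p\Z$. For an $E$-subspace $Y\subset W$, let
$A_Y$ be the abelian scheme over $\cO$ attached to $\Lambda\cap V_Y$. Inclusions
of subspaces induce homomorphisms of these schemes. We compute $R\Gamma$ using
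Godement resolutions, so that it is functorial on the level of complexes.

\begin{lem}\label{lem:smith}
Let $\cF_k(Y)=R\Gamma(A_{Y,k},L)$. Then the map $K(\cF_k)\to K(k)$ given by
restriction to the origin is nonzero in the derived category of
$k[\Sigma]$-modules.
\end{lem}

\begin{proof}
We show that the map is nonzero on hypercohomology $H^j(\Sigma,-)$ for large
$j$. The group $\Sigma$ permutes the chains of positive length freely. The
corresponding columns are therefore induced from the trivial group, and they
contribute nothing when $j$ is large. Writing $A=A_{W,k}$, it remains to show
that
\[
H^j_\Sigma(A,L)\longrightarrow H^j(\Sigma,k)\cong k
\]
is onto for large $j$.

The fixed set $A^\Sigma$ is finite, because $\rho-1$ is an isogeny. Choose a
$\Sigma$-stable affine open set $U$ that contains it. On $A\smallsetminus
A^\Sigma$ and $U\smallsetminus A^\Sigma$ the action is free. There, equivariant
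cohomology is coherent cohomology of the quotient, which vanishes in large
degrees. By Mayer--Vietoris, $H^j_\Sigma(A,L)=H^j(\Sigma,L(U))$ for large $j$.

Our assumption on $\Lambda$ implies that $L$ is the $p$th power of a
$\Sigma$-invariant line bundle $L'$. Choose $s\in L'(U)$ with $s(0)\ne0$. Then
$\prod_{\sigma\in\Sigma}\sigma(s)$ is an invariant element of $L(U)$ that does
not vanish at the origin. Thus evaluation $L(U)\to k$ has an equivariant
section, and it is onto in cohomology.
\end{proof}

\subsection{The criterion}\label{ssec:crit}

Fix $E$-hyperplanes $X_1,X_2\subset W$, neither of which contains a member of
$\cP$. Set
\[
\cP_i=\{Y\cap X_i:Y\in\cP\},\qquad \cP^+=\cP\cup\cP_1\cup\cP_2 .
\]
Fix a $(\Gamma\times\Sigma)$-stable lattice $\Lambda_0\subset V_W$ with
$\omega(\Lambda_0,\Lambda_0)\subset2p\Z$. Let $\Gamma_0$ be a congruence
subgroup that satisfies the first part of Lemma~\ref{lem:weil} for each of the
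lattices $\Lambda_0\cap V_Y$, $Y\in\cP^+$.

Given $v_1,v_2\in(V\otimes_EN)_\fp$, define $\fo$-submodules of $(V_W)_\fp$ by
\begin{align*}
Z&=(\fo v_1+\fo v_2)\otimes\Delta^*,\\
Z_0&=(\fo v_1+\fo v_2)\otimes\Delta+\varpi Z,\\
Z_i&=Z_0+\fo v_i\otimes\Delta^*\qquad(i=1,2).
\end{align*}
We write $z_Y$ for the projection of $z$ to $(V_Y)_\fp$.

\begin{prop}\label{prop:crit}
Let $H\le\Gamma_0$. Suppose that there are $v_1,v_2$ such that, for all
$\gamma\in H$:
\begin{enumerate}
\item $(\gamma-1)z_Y\in\Lambda_0\otimes\Z_p$ for $z\in Z$ and $Y\in\cP^+$;
\item $Q_\gamma(z_Y)\equiv Q_\gamma(z)\pmod{\Z_p}$ for $z\in Z$ and $Y\in\cP$;
\item $Q_\gamma(z)$ and $Q_\gamma(z_Y)$ lie in $\Z_p$ for $z\in Z_i$ and
$Y\in\cP_i$, $i=1,2$.
\end{enumerate}
If $Q_\gamma(Z)\not\subset\Z_p$ for some $\gamma\in H$, then $\Hom(H,\Q)\ne0$.
\end{prop}

\begin{proof}
Assume that $\Hom(H,\Q)=0$. We build a class to which Lemma~\ref{lem:axes}
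applies, and then contradict Lemma~\ref{lem:smith}.

\medskip\noindent\textbf{Deforming the line bundle.}
Let $\Lambda\subset\Lambda_0$ be the sublattice of $p$-power index with
$\Lambda^\vee\otimes\Z_p=\Lambda_0^\vee\otimes\Z_p+Z_0$, and form the abelian
schemes $A_Y$. By condition 1 and the inclusion $(\rho-1)Z\subset Z_0$, the
group $H\times\Sigma$ preserves $\Lambda$ and fixes every element of $Z$ modulo
$\Lambda^\vee\otimes\Z_p$.

The map $a\mapsto\varpi av_i\otimes w$ is $E_\fp$-linear, so it comes from an
element of $\Hom(A_\Phi,A_W^\vee)\otimes\Q_p$. It carries the Tate module $\fo$
of $G$ into the Tate module $\Lambda^\vee\otimes\Z_p$ of $A_W^\vee$. It is
therefore a homomorphism $G\to A_W^\vee[p^\infty]$. Adding these two
homomorphisms gives a morphism
\[
C\times C\longrightarrow A_W^\vee,\qquad(a,b)\longmapsto
x(a,b)=(av_1+bv_2)\otimes w .
\]
Since $C\times C$ is flat and reduced, this morphism is fixed by
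$H\times\Sigma$. Let $\cL$ be the tensor product of $L$ with the pullback of the
Poincar\'e bundle. It is an $(H\times\Sigma)$-equivariant line bundle on
$A_{W,R}$, and it reduces to $L$ modulo $\fm$.

For $Y\in\cP^+\cup\{0\}$, set $\cF(Y)=R\Gamma(A_{Y,R},\cL)$. On the closed
fiber, $L$ is nondegenerate, so it has cohomology in only one degree
\cite[\S 16]{Mumford}. By cohomology and base change, $\cF(Y)$ has a single
cohomology module, which is free and whose formation commutes with base change.
The generic fiber shows that it lies in degree $\dim Y$.

\medskip\noindent\textbf{The action of $H$.}
By condition 3, the bilinear form associated with $Q_\gamma$ is integral on
$Z_0\times Z_i$, hence on $Z_0\times Z$. Therefore $Q_\gamma$ is constant modulo
$\Z_p$ on each coset of $Z_0$ in $Z$. Expanding \eqref{eq:Q} and using
condition 3 again, we find
\[
\ee\big(Q_\gamma(x(a,b))\big)=\chi_{t(\gamma)}(a,b),\qquad
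t(\gamma)=\ip ww\,q_\gamma(v_1,v_2)\in\varpi^{-1}\fd^{-1}.
\]
The last hypothesis of the proposition says that $t(\gamma)\notin\fd^{-1}$ for
some $\gamma\in H$.

At the point $(a,b)$, with $x=x(a,b)$, the bundle $\cL$ restricts to $L\otimes
L_{x_Y}$ on $A_Y$. The dual of $\Lambda\cap V_Y$ is the projection of
$\Lambda^\vee$ to $V_Y$, and likewise for $\Lambda_0$. So the classes in the
second part of Lemma~\ref{lem:weil} are represented by the $z_Y$ with $z\in
x+Z_0$. An $R$-linear endomorphism of a free module is determined by its values
at the points $(a,b)$. Lemma~\ref{lem:weil} and conditions 1--3 now give:
\begin{itemize}
\item[(i)] for $Y\in\cP$, each $\gamma\in H$ acts on $H^*(\cF(Y))$ by the scalar
$\chi_{t(\gamma)}$, which is $1$ modulo $I_1$ and modulo $I_2$;
\item[(ii)] for $Y\in\cP_i$, the group $H$ acts trivially on
$H^*(\cF(Y))\otimes_RR_i$.
\end{itemize}

\medskip\noindent\textbf{The class $\theta$.}
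Let $M=H^d(K(\cF))$ and $P=\Hom_R(M,B\otimes R)$. By Lemma~\ref{lem:K} these are
free $R$-modules, and restriction to the origin is a morphism $M[-d]\to(B\otimes
R)[2-d]$ in the derived category of $R[H\times\Sigma]$-modules. This is a class
\[
\theta\in\Ext^2_{R[H\times\Sigma]}(M,B\otimes R)=H^2(H\times\Sigma,P).
\]
Its formation commutes with base change to $R_1$, $R_2$, and $k$. By (i), the
group $H$ acts on $P$ by triangular matrices, and the diagonal entries of
$\gamma$ all equal $\chi_{-t(\gamma)}$. Lemma~\ref{lem:group} then gives the
second hypothesis of Lemma~\ref{lem:axes}, and Lemma~\ref{lem:unip} shows that
$H$ acts trivially on $M/I_iM$ and on $P/I_iP$.

Over $R_i$, restriction to the origin factors $H$-equivariantly through the
functor $Y\mapsto R\Gamma(A_{Y\cap X_i,R_i},\cL)$. By Lemma~\ref{lem:K} with
$c=1$, the complex $K$ of this functor has a single cohomology module $M_i$,
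which is free and lies in degree $d-1$. Hence the image of $\theta$ in
$H^2(H,P/I_iP)$ is the cup product of two classes, lying in
\[
H^1\big(H,\Hom(M/I_iM,M_i)\big)\quad\text{and}\quad
H^1\big(H,\Hom(M_i,B\otimes R_i)\big).
\]
By (ii) and Lemma~\ref{lem:unip}, both groups vanish. This establishes the first
hypothesis of Lemma~\ref{lem:axes}. We conclude that $\theta$ maps to zero in
$H^2(\Sigma,P/\fm P)$. However, its image there is the morphism of
Lemma~\ref{lem:smith}, which is nonzero.
\end{proof}

\section{Real and complex hyperbolic lattices}\label{sec:proofs}

It remains to choose $X_1$ and $X_2$, and then to find $v_1,v_2$ for each
nontrivial subgroup $H$ of a sufficiently deep congruence subgroup $\Gamma_0$.
We begin with an estimate common to both theorems.

Fix a norm on $V_\fp$, and let $\delta=\sup_{\gamma\in H}\|\gamma-1\|$. This is
positive because $H\ne1$. By shrinking $\Gamma_0$ we can make it as small as we
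like, uniformly in $H$. The constants implicit in $\asymp$ below are independent
of $H$. For small $\delta$, the identity
$\gamma-\gamma^{-1}=(\gamma-1)(1+\gamma^{-1})$ shows that the forms $q_\gamma$
on $V_\fp$ satisfy
\begin{equation}\label{eq:size}
\sup_{\gamma\in H}\|q_\gamma\|\asymp\delta .
\end{equation}
In both proofs we will choose $v_i$ with $\|v_i\|\asymp\delta^{-1/2}$. Then
$\|(\gamma-1)z_Y\|=O(\delta^{1/2})$ for $z\in Z$ and $Y\in\cP^+$. Thus condition
1 of Proposition~\ref{prop:crit} holds once $\Gamma_0$ is deep enough.

\subsection{Lattices in $\SO(n,1)$}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Up to commensurability, a lattice of type II is an arithmetic subgroup $\Gamma$
of $\SU(V,g)$. Here $V$ is a right module over a quaternion algebra $D$ over a
totally real field $F$, the algebra $D$ splits at all real places, and $g$ is
skew-hermitian for the standard involution. The case $D=M_2(F)$ gives the
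lattices of type I with $n$ odd. Those with $n$ even embed in these, so it is
enough to treat $\Gamma$ for arbitrary $D$.

Choose a finite place $\fp$ at which $D$ splits. By weak approximation there is
a CM extension $E/F$ that is ramified at $\fp$ and nonsplit at every place where
$D$ ramifies. Then $E$ embeds in $D$, and we are in case (A) of
\S\ref{ssec:group}. The alternating form $\omega=\Tr_{F/\Q}\mathrm{Trd}\,g$
satisfies $\omega(xa,y)=\omega(x,y\bar a)$ for $a\in D$. So it equals
$\Tr_{E/\Q}h$ for a skew-hermitian form $h$ on the $E$-vector space $V$, and
$\Gamma\le\SU(V,h)(F)$.

Let $v$ be $\fp$ or a real place, and let $\epsilon\in D_v$ be an idempotent of
rank one. The $F_v$-subspace $U_v=V_v\epsilon$ is $\Gamma$-stable. It is
isotropic for $\mathrm{Trd}\,g$, since $\epsilon\bar\epsilon=0$. Also
$V_v=U_v\otimes_{F_v}E_v$, since $E_v$ is a field. Thus $h$ is, at $v$, a purely
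imaginary multiple of the hermitian extension of the quadratic form on $U_v$
that defines the orthogonal group. In particular $h$ has the signatures required
in \S\ref{ssec:action}, and $\Gamma$ lies in an arithmetic subgroup of
$\SU(V,h)$. Choose $\Phi$ as in Lemma~\ref{lem:group} and rescale $h$ to be
adapted to it.

For $\gamma\in\Gamma$, the form $Q_\gamma$ vanishes on $U_\fp$, because $U_\fp$
is stable and isotropic. Applying this to all $F_\fp$-multiples of a vector
gives
\begin{equation}\label{eq:iso}
q_\gamma(f,f)=0\qquad\text{for all }f\in U_\fp .
\end{equation}

Take $X_1=X_2=(n_2\otimes w)^\perp$. By \eqref{eq:flat}, $w$ has nonzero
projection to every flat, so this hyperplane contains no member of $\cP$. Let
$H$ be a nontrivial subgroup of $\Gamma\cap\Gamma_0$. By \eqref{eq:size}, two
members $f_1,f_2$ of a fixed basis of $U_\fp$ satisfy $\sup_{\gamma\in
H}|q_\gamma(f_1,f_2)|\asymp\delta$. Multiply them by elements of $E_\fp$ of
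absolute value $\asymp\delta^{-1/2}$, chosen so that
\begin{equation}\label{eq:norm1}
\sum_{\gamma\in H}\fo\,q_\gamma(f_1,f_2)=p\varpi^{-1}\fd^{-1}.
\end{equation}
By \eqref{eq:iso}, we still have $q_\gamma(f_i,f_i)=0$. Set $v_i=f_i\otimes
n_1$. An element of $Z$ has the form $z=v_1\otimes m_1+v_2\otimes m_2$ with
$m_i\in\fo\otimes\Delta^*$, and
\[
Q_\gamma(z)=\Tr_{E_\fp/\Q_p}\big(q_\gamma(f_1,f_2)\ip{m_1}{m_2}\big).
\]

By \eqref{eq:flat}, projection to $Y\in\cP$ changes $\ip{m_1}{m_2}$ by an
element of $\fo$. Since $\varpi$ divides $p$, this gives condition 2. If $z\in
Z_i$, then $\ip{m_1}{m_2}\in\varpi p^{-1}\fo$, so $Q_\gamma(z)\in\Z_p$. Moreover
$z_{Y\cap X_i}=z_Y$, so condition 3 follows from condition 2. Finally,
$\ip{m_1}{m_2}$ takes every value in $p^{-1}\fo$ as $z$ ranges over $Z$. By
\eqref{eq:norm1}, some $Q_\gamma$ is not integral on $Z$.

Proposition~\ref{prop:crit} gives $\Hom(H,\Q)\ne0$, so $\Gamma\cap\Gamma_0$ is
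locally indicable. The second statement of the theorem follows from \cite{BH}
and the classification of arithmetic lattices, together with \cite{Agol,Wise}
for $n=3$.
\end{proof}

\subsection{Lattices in $\SU(n,1)$}

There is no analogue of \eqref{eq:iso} for a general unitary group. Instead we
use isotropic vectors of $N_\fp$, and the choice of the hyperplanes $X_i$ now
matters.

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Let $\fp$ be a place as in the statement, and let $\varpi\in F$ be a totally
positive uniformizer at $\fp$. We are in case (B) of \S\ref{ssec:group}. Choose
$\Phi$ as in Lemma~\ref{lem:group}. Up to commensurability, $\Gamma$ is an
arithmetic subgroup of $\SU(V,h)$ with $h$ adapted to $\Phi$.

Since $E/F$ is at most tamely ramified at $\fp$, there is $\eta\in\fo$ with
$\eta+\bar\eta=1$. Since $1-p^3$ is a square in $\Z_p^\times$, some
$n_2'\in\Z_p^\times n_2$ has norm $-1$. The vectors
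\[
e_1=n_1+n_2',\qquad e_2=\eta n_1-\bar\eta n_2'
\]
are isotropic, satisfy $\ip{e_1}{e_2}=1$, and form a basis of $N_0=\fo n_1+\fo
n_2$. Define lattices in $W_\fp$ by
\[
\Xi=N_0\otimes\Delta^*,\qquad \Xi_0=N_0\otimes\Delta+\varpi\Xi,\qquad
\Xi_i=\Xi_0+\fo e_i\otimes\Delta^*,
\]
and set $(m,m')=p\varpi^{-1}\ip m{m'}$. We have $(\Xi_0,\Xi)\subset\fo$, and
$e_i$ is isotropic, so
\begin{equation}\label{eq:int}
(\Xi_i,\Xi_i)\subset\fo .
\end{equation}
Since $\varpi^2$ divides $p$, the congruence \eqref{eq:flat} gives
\begin{equation}\label{eq:proj}
(m_Y,m'_Y)\equiv(m,m')\pmod{\varpi\fo}\qquad\text{for }m,m'\in\Xi,\ Y\in\cP .
\end{equation}

Choose $y_i\in N$ congruent to $e_i+\varpi\eta e_{3-i}$ modulo $\varpi^2N_0$,
and set $x_i=y_i\otimes w$ and $X_i=x_i^\perp$. Then $x_i\in\Xi_i$ and
$(x_i,x_i)\equiv p-1\pmod\varpi$. By \eqref{eq:proj}, $(x_{i,Y},x_{i,Y})$ is a
unit for each $Y\in\cP$. In particular $X_i$ does not contain $Y$. For
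$m\in\Xi_i$, \eqref{eq:int} and \eqref{eq:proj} now give
\begin{equation}\label{eq:hyp}
(m_{Y\cap X_i},m_{Y\cap X_i})
=(m_Y,m_Y)-\frac{(m_Y,x_{i,Y})(x_{i,Y},m_Y)}{(x_{i,Y},x_{i,Y})}\in\fo .
\end{equation}

The form $\varpi h$ is also adapted to $\Phi$. Choose $\Gamma_0$ as in
\S\ref{ssec:crit} for both $h$ and $\varpi h$, and let $H\le\Gamma_0$ be
nontrivial. A hermitian form on $V_\fp$ is determined by its values $q(f,f)$ on
a fixed finite set of vectors. By \eqref{eq:size}, one of these vectors $f$
satisfies $\sup_{\gamma\in H}|q_\gamma(f,f)|\asymp\delta$. Multiply $f$ by a
power of $\varpi$ of absolute value $\asymp\delta^{-1/2}$, and replace $h$ by
$\varpi h$ if the parity of the valuation requires it. In this way we arrange
that the elements
\[
c_\gamma=\varpi p^{-1}q_\gamma(f,f),\qquad\gamma\in H,
\]
generate the inverse different of $F_\fp/\Q_p$ as a fractional ideal.

Set $v_i=f\otimes e_i$. Then $Z=f\otimes\Xi$ and $Z_i=f\otimes\Xi_i$, and for
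every $m\in W_\fp$ we have
\[
Q_\gamma(f\otimes m)=\Tr_{F_\fp/\Q_p}\big(c_\gamma\,(m,m)\big).
\]
Condition 2 follows from \eqref{eq:proj}, and condition 3 follows from
\eqref{eq:int} and \eqref{eq:hyp}. Finally, for $a\in\cO_{F,\fp}$ the vector
$m=(e_1+a\eta e_2)\otimes w$ lies in $\Xi$ and has $(m,m)=(p-1)a/\varpi$. Hence
some $Q_\gamma$ is not integral on $Z$. Proposition~\ref{prop:crit} gives
$\Hom(H,\Q)\ne0$, so $\Gamma_0$ is locally indicable.

For the last statement, an odd prime dividing the discriminant of $F$ lies under
a place that is ramified over $\Q$. A quadratic extension is at most tamely
ramified at such a place.
\end{proof}

\begin{rem}
Ramification of $\fp$ over $\Q$ was used twice, in Lemma~\ref{lem:group} and in
\eqref{eq:proj}. The prime $p=2$ is allowed. For example,
Theorem~\ref{thm:complex} applies to every CM extension of $\Q(\sqrt5)$, and
also to $\Q(\sqrt2,\sqrt{-3})/\Q(\sqrt2)$.
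\end{rem}

\end{document}
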